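# The critical angle for Gaussian estimates on open sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L=-\operatorname{div}(A\nabla\cdot)$ be an elliptic operator with bounded measurable complex coefficients on an arbitrary open subset of $\mathbb R^d$. We determine which bounds on the angle of the numerical range of $A$ force Gaussian estimates for the Dirichlet heat kernel. In the plane, the estimates hold on every open set exactly up to the angle $\pi/4$, and Wiener's criterion holds exactly below it. The kernel bound extends to mixed boundary conditions with no assumption on the Dirichlet part. For $d\ge3$ no angle suffices, not even the angle zero of self-adjoint operators, and the known range of $L^q$-extrapolation for $p$-elliptic operators is sharp for every $p$.

## 1. Introduction

Let $d\ge2$, let $O\subseteq\mathbb R^d$ be open, and let $A\colon O\to\mathbb C^{d\times d}$ be measurable and elliptic, that is,
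$$\operatorname{Re}(A\xi\cdot\bar\xi)\ge\lambda|\xi|^2,\qquad |A\xi|\le\Lambda|\xi|\qquad(\xi\in\mathbb C^d)$$
almost everywhere, with $\lambda>0$. We realize $L=-\operatorname{div}(A\nabla\cdot)$ in $L^2(O)$, at first with Dirichlet conditions on all of $\partial O$. For real $A$, two classical properties hold whatever $O$ is [2, 19]:

**(G)** The semigroup $e^{-tL}$ has a kernel with
$$|K_t(x,y)|\le Ct^{-d/2}e^{-c|x-y|^2/t}\qquad(t>0).$$

**(W)** The operator $L$ has the same regular boundary points as the Laplacian.

Here $x_0\in\partial O$ is *regular* for $L$ if every $u\in H^1_0(O)$ that solves $Lu=0$ in $O\cap B(x_0,\rho)$ for some $\rho>0$ tends to $0$ at $x_0$.

For complex $A$ there is no maximum principle. In the plane, (G) still holds for every $A$ when $O=\mathbb R^2$ [6]. Böhnlein, Ciani and Egert [7, Thm. 10.1] obtain Gaussian bounds, together with Hölder continuity of the kernel, on planar sets whose Dirichlet boundary is a $1$-set. In all dimensions they treat small complex perturbations of real matrices when $O^c$ is locally $2$-fat; see also [3, 14]. On arbitrary open sets, Ouhabaz [22] proves Gaussian bounds if $\operatorname{Im}A$ is antisymmetric and sufficiently smooth.

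In the plane all weak solutions are locally Hölder continuous. One might therefore expect that geometry matters only for the continuity of the kernel and not for its size. We show that this depends on the **angle**
$$\omega(A):=\operatorname*{ess\,sup}_{x\in O}\ \sup_{\xi\ne0}\ |\arg(A(x)\xi\cdot\bar\xi)|\in[0,\pi/2).$$

**Theorem 1.1.** *Let $d=2$ and $\omega\in[0,\pi/2)$. Consider all open sets $O\subseteq\mathbb R^2$ and all elliptic $A$ with $\omega(A)\le\omega$.*

*(i) Property (G) holds for all such pairs if and only if $\omega\le\pi/4$. In this case its constants depend only on $\lambda$ and $\Lambda$.*

*(ii) Property (W) holds for all such pairs if and only if $\omega<\pi/4$.*

No smoothness and no bound on $\Lambda/\lambda$ is imposed. In particular, every self-adjoint operator in the plane has both properties.

### The geometric framework

The kernel bound also holds for mixed boundary conditions. We start from a locally uniform domain $\Omega$, impose Dirichlet conditions on an arbitrary closed set $D\subseteq\overline\Omega$, and impose Neumann conditions on the rest of $\partial\Omega$. The choice $\Omega=\mathbb R^2$ gives the setting above. Precise definitions are in Section 2.

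**Theorem 1.2.** *Let $\Omega\subseteq\mathbb R^2$ be locally uniform, $D\subseteq\overline\Omega$ closed, $O=\Omega\setminus D$ and $\omega(A)\le\pi/4$. Then $e^{-tL}$ has a kernel with*
$$|K_t(x,y)|\le C(1+t^{-1})e^{-c|x-y|^2/t}\qquad(t>0).$$
*The constants depend only on $\lambda$, $\Lambda$ and $\Omega$.*

The proofs fall into three parts.

**Up to the critical angle (Sections 3 to 5).** We test the equation with the solution times a Green function. This is the method of weighted positivity, which Maz'ya [20] developed for higher order operators with constant real coefficients. Our Green function is complex, and so is the energy density. We show that, up to a bounded error, the Green function takes values in the same sector as the energy density. Their pairing then has the right sign when $2\omega\le\pi/2$. The remaining term is handled with a primitive built from radial averages of the solution.

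**Beyond the critical angle (Section 6).** We construct a disc with countably many circular holes and a scalar coefficient with the two values $e^{\pm i\omega}$. For $\omega>\pi/4$, the operator $e^{-tL}$ does not map $C_c^\infty(O)$ into $L^\infty(O)$ for any $t>0$.

The mechanism is the voltage divider of circuit theory. A small hole multiplies the solution nearby by $(1+Z_1/Z_2)^{-1}$, where $Z_1,Z_2$ are the impedances of two nested annuli. This factor can exceed $1$ in modulus exactly when $\arg(Z_1/Z_2)$ can exceed $\pi/2$. Logarithmic correctors for small holes are classical [10]. A related amplification by obstacles appears in Li's recent counterexamples for the polyharmonic operator [18].

**Higher dimensions (Section 7).** For $d\ge3$, property (G) can fail even on $\mathbb R^d$ [5, 15, 21]. A substitute comes from $p$-ellipticity, introduced in [8, 12] after [9]. The matrix $A$ is *$p$-elliptic* if
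$$\operatorname{Re}(A\xi\cdot\bar\xi)+|1-2/p|\operatorname{Re}(A\xi\cdot\xi)\gtrsim|\xi|^2 .$$
If this holds for some $p\ge2$, then the Dirichlet semigroup on any open set extends to $L^q$ for $2\le q\le pd/(d-2)$; see [13] and also [14]. For $p=2$ this range is optimal, by Hofmann, Mayboroda and McIntosh [16]. We know of no such result for $p>2$.

**Theorem 1.3.** *Let $d\ge3$ and $O=\mathbb R^d$. In each of the following cases there is an elliptic $A$ such that $Lu=0$ has a locally unbounded weak solution and $e^{-tL}$ is not $L^q$-bounded for any $t>0$.*

*(i) Given $p\in(2,\infty)$ and $q>pd/(d-2)$, the matrix $A$ can be taken complex symmetric and $p$-elliptic, with $\omega(A)\le\arccos(1-2/p)$.*

*(ii) Given $q>2d/(d-2)$, the matrix $A$ can be taken Hermitian, so that $L$ is self-adjoint.*

Thus the range in [13] is sharp for every $p$. Letting $p\to\infty$ shows that the perturbation threshold in [7, Cor. 9.2] cannot be expressed by the angle alone. The self-adjoint counterexamples previously known to us concern systems or operators of higher order [11].

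## Notation

- $X\lesssim Y$ means $X\le CY$, with $C$ independent of the relevant parameters. We write $X\simeq Y$ if both $X\lesssim Y$ and $Y\lesssim X$.
- $\xi\cdot\eta=\sum_j\xi_j\eta_j$ is bilinear, and $(u\,|\,v)=\int u\bar v$.
- $S_\omega=\{z\ne0:|\arg z|\le\omega\}\cup\{0\}$.
- $(u)_E$ is the average of $u$ over $E$.
- $\|\cdot\|_p$ and $\|\cdot\|_{1,p}$ are the norms of $L^p$ and $W^{1,p}$, and $p'$ is the conjugate exponent.
- Functions in $H^1_0$ are extended by zero.

## 2. Operator theoretic and geometric setting

Until the end of Section 6 we have $d=2$.

**Definition 2.1.** A domain $\Omega$ is **locally uniform** if there are $\varepsilon,\delta>0$ with the following property. Any distinct $x,y\in\Omega$ with $|x-y|<\delta$ are joined in $\Omega$ by a curve of length at most $|x-y|/\varepsilon$ whose points $z$ satisfy
$$\operatorname{dist}(z,\partial\Omega)\ge\varepsilon\,\frac{|z-x|\,|z-y|}{|x-y|}.$$
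We allow $\Omega=\mathbb R^2$.

Such a domain satisfies
$$|\Omega\cap B(x,R)|\gtrsim R^2\qquad(x\in\overline\Omega,\ R\le1).\tag{2.1}$$
By Jones' theorem [17], there is one extension operator $W^{1,p}(\Omega)\to W^{1,p}(\mathbb R^2)$ that is bounded for all $p\in(1,\infty)$. The constants depend only on $p,\varepsilon,\delta$ and a lower bound for the diameter. They are therefore uniform over the dilates $\rho^{-1}\Omega$, $\rho\le1$. In Sections 2 to 4, implicit constants depend only on these geometric parameters and on $\lambda,\Lambda$.

Let $D\subseteq\overline\Omega$ be closed and $O=\Omega\setminus D$. Let $V$ be the closure in $H^1(\Omega)$ of the restrictions of functions in $C_c^\infty(\mathbb R^2\setminus D)$. This is the form domain used in [7], with Dirichlet part $D\cap\partial O$. For $\Omega=\mathbb R^2$ it is $H^1_0(O)$.

We put $A=\lambda\,\mathrm{Id}$ on $\Omega\cap D$ and define on $H^1(\Omega)$
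$$a(u,v):=\int_\Omega A\nabla u\cdot\overline{\nabla v},\qquad b(u,v):=a(u,v)+(u\,|\,v).$$
The operator $L$ is associated with $a|_{V\times V}$ in $L^2(O)$. Its adjoint has coefficients $A^*$, and $\omega(A^*)=\omega(A)$. We need two standard results.

**Proposition 2.2.** *For measurable $E,F\subseteq O$, $t>0$ and $h\in L^2(O)$,*
$$\|1_Fe^{-tL}1_Eh\|_2+\|1_F\,tLe^{-tL}1_Eh\|_2\lesssim e^{-c\operatorname{dist}(E,F)^2/t}\|h\|_2 .$$

The bound for the first term is [7, Prop. 2.5]. Applying it to $e^{i\theta}A$ for small $|\theta|$ and using Cauchy's formula gives the second.

**Proposition 2.3 (Meyers' estimate).** *There is $q\in(2,4]$, depending only on ellipticity and geometry, such that the following holds for $p\in\{q',q\}$. If $w\in H^1(\Omega)$ and $|b(\varphi,w)|\le M\|\varphi\|_{1,p'}$ for all $\varphi\in H^1(\Omega)\cap W^{1,p'}(\Omega)$, then $\|w\|_{1,p}\lesssim M$.*

Indeed, by extension the spaces $W^{1,p}(\Omega)$ form a complex interpolation scale. The form $b$ induces bounded maps $W^{1,p}(\Omega)\to W^{1,p'}(\Omega)^*$, and the map for $p=2$ is invertible. By Šneĭberg's theorem in the quantitative form of [4, Thm. A.1], they are invertible for $p$ near $2$, with bounded and consistent inverses.

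We fix this $q$ and put $\mu:=1-2/q\le1/2$. Then $\frac1q+\frac12+\frac\mu2=1$, and on $\Omega$ we have the embeddings
$$W^{1,q}\subseteq L^\infty\cap\dot C^\mu,\qquad W^{1,q'}\subseteq L^2\cap L^{2/\mu},\qquad H^1\subseteq L^2\cap L^{2/\mu}.\tag{2.2}$$
Consequently $\|uG\|_{1,2}\lesssim\|u\|_{1,2}\|G\|_{1,q}$. Approximating both factors by smooth functions shows that
$$uG\in V\qquad(u\in V,\ G\in W^{1,q}(\Omega)).\tag{2.3}$$

## 3. Weighted positivity

Fix $y\in\overline\Omega$ and write $B_R=B(y,R)$. For $R\le1$ let $\ell_R(\varphi):=(\varphi)_{\Omega\cap B_R}$. Define the regularized Green function $G_R\in H^1(\Omega)$ by
$$b(\varphi,G_R)=\ell_R(\varphi)\qquad(\varphi\in H^1(\Omega)).$$
It does not depend on any Dirichlet condition. Let $r=2^{-n}$ with $n\ge4$, and put
$$G:=G_r,\qquad \vartheta_r(x):=\log\frac1{\max(|x-y|,r)}.$$
The goal of this section is the following inequality.

**Theorem 3.1.** *Let $\omega(A)\le\omega\le\pi/4$. There are $\kappa,C>0$, depending only on ellipticity and geometry, such that every $u\in H^1(\Omega)$ that vanishes outside $B_{1/4}$ satisfies*
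$$\frac12|\ell_r(u)|^2+\kappa\cos(2\omega)\int_\Omega\vartheta_r|\nabla u|^2\le\operatorname{Re}a(u,uG)+C\|u\|_{1,2}^2 .$$

We split $B_1$ into the annuli $T_k:=B_{2^{-k}}\setminus B_{2^{-k-1}}$, $0\le k<n$, and the ball $T_n:=B_r$. The first step is to locate the values of $G$ on these sets.

**Lemma 3.2.** *Let $\omega(A)\le\omega$. Then $\|G\|_{1,q'}\lesssim1$. For each $0\le k\le n$ there is $g_k\in S_\omega$ with $|g_k|\simeq1+k$ such that*
$$\|G-g_k\|_{L^\infty(\Omega\cap T_k)}\lesssim1,\qquad\|\nabla G\|_{L^q(\Omega\cap T_k)}\lesssim2^{k\mu}.$$

**Proof.** Let $r\le R\le1$. By (2.1) and (2.2),
$$|\ell_R(\varphi)|\lesssim R^{-\mu}\|\varphi\|_{1,q'},\qquad|\ell_R(\varphi)|\lesssim\|\varphi\|_{1,q},\qquad|\ell_r(\varphi)-\ell_R(\varphi)|\lesssim R^\mu\|\varphi\|_{1,q}.$$
Proposition 2.3 turns these bounds into
$$\|G_R\|_{1,q}\lesssim R^{-\mu},\qquad\|G_R\|_{1,q'}\lesssim1,\qquad\|G-G_R\|_{1,q'}\lesssim R^\mu.\tag{3.1}$$

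Put $g(R):=\ell_R(G_R)$. Since $g(R)=b(G_R,G_R)$, this number lies in $S_\omega$, and
$$|g(R)|\simeq\|\ell_R\|^2_{H^1(\Omega)^*}\simeq\log(2/R).$$
The upper bound in the last relation follows by extending $\varphi$ to the plane and using Poincaré's inequality on dyadic annuli together with Cauchy–Schwarz. For the lower bound, evaluate $\ell_R$ at $\log_+\big(2/\max(|x-y|,R)\big)$. The first estimate in (3.1) and the Hölder embedding give
$$|G_R-g(R)|\lesssim1\quad\text{on }\Omega\cap B_{4R}.\tag{3.2}$$

**(1) $k\ge n-1$.** The claims follow from (3.1) and (3.2) with $R=r$ and $g_k:=g(r)$.

**(2) $k\le n-2$.** Let $R:=2^{-k-2}\ge r$ and $H:=G-G_R$. Pick a real $\eta\in C_c^\infty(B_{8R}\setminus\overline{B_R})$ with $\eta=1$ on $T_k$ and $|\nabla\eta|\lesssim R^{-1}$. For every $\varphi\in H^1(\Omega)$ we have $b(\eta\varphi,H)=\ell_r(\eta\varphi)-\ell_R(\eta\varphi)=0$. Therefore
$$b(\varphi,\eta H)=\int_\Omega\bar H\,A\nabla\varphi\cdot\nabla\eta-\varphi\,A\nabla\eta\cdot\overline{\nabla H}.$$
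Hölder's inequality and (2.2) give $\|v\|_{L^q(\Omega\cap B_{8R})}\lesssim R^{2/q-\mu}\|v\|_{1,q'}$. We use this for $v=H$ in the first term and for $v=\varphi$ in the second. With (3.1) we obtain
$$|b(\varphi,\eta H)|\lesssim R^{-1+2/q-\mu}\|H\|_{1,q'}\|\varphi\|_{1,q'}\lesssim R^{-\mu}\|\varphi\|_{1,q'}.$$
Proposition 2.3 yields $\|\eta H\|_{1,q}\lesssim R^{-\mu}$. Since $\eta H$ vanishes on $\Omega\cap B_R$, the Hölder embedding shows that $|H|\lesssim1$ on $\Omega\cap T_k$. The claims for $G=G_R+H$ now follow from (3.1) and (3.2), with $g_k:=g(R)$. ∎

**Proof of Theorem 3.1.** By the product rule,
$$a(u,uG)=\int_\Omega\bar G\,A\nabla u\cdot\overline{\nabla u}+\int_\Omega A(\bar u\nabla u)\cdot\overline{\nabla G}=:\mathrm{(I)}+\mathrm{(II)}.$$

**Estimate for (I).** The number $z=A\nabla u\cdot\overline{\nabla u}$ lies in $S_\omega$ and satisfies $|z|\simeq|\nabla u|^2$. On $\Omega\cap T_k$, Lemma 3.2 gives
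$$\operatorname{Re}(\bar Gz)\ge\cos(2\omega)|g_k||z|-C|z|.$$
As $\cos(2\omega)\ge0$ and $\vartheta_r\lesssim|g_k|$ on $T_k$, we get
$$\operatorname{Re}\mathrm{(I)}\ge\kappa\cos(2\omega)\int_\Omega\vartheta_r|\nabla u|^2-C\|\nabla u\|_2^2 .$$

**A radial approximation.** Extend $u$ to a function in $H^1(\mathbb R^2)$ of comparable norm that vanishes outside $B_{1/2}$. Put $c_k:=(u)_{T_k}$ for $k<n$ and $c_n:=\ell_r(u)$. Note that $c_0=0$.

Let $c$ be the function of $\rho=|x-y|$ that equals $c_k$ at $\rho=2^{-k}$, is affine between consecutive such radii, and is constant for $\rho\le r$ and for $\rho\ge1$. Let $e_k:=\|\nabla u\|_{L^2(T_k\cup T_{k+1})}$, where $T_{n+1}:=\varnothing$. Then $\sum_ke_k^2\lesssim\|u\|_{1,2}^2$.

The Sobolev–Poincaré inequality on $T_k\cup T_{k+1}$, together with (2.1) for the average $c_n$, gives $|c_{k+1}-c_k|\lesssim e_k$ for $k<n$. For all $k\le n$ it gives
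$$\|\nabla c\|_{L^2(T_k)}\lesssim e_k,\qquad\|u-c\|_{L^{2/\mu}(T_k)}\lesssim2^{-k\mu}e_k.\tag{3.3}$$

**Estimate for (II).** Define the radial function $\Phi(\rho):=-\int_\rho^1\overline{c(s)}\,c'(s)\,ds$. It satisfies $\nabla\Phi=\bar c\,\nabla c$ and $\operatorname{Re}\Phi=|c|^2/2$. The function
$$\varphi:=\bar c\,(u-c)+\Phi$$
belongs to $H^1(\Omega)$ and vanishes outside $B_1$. Its gradient is $\bar c\,\nabla u+(u-c)\nabla\bar c$, so
$$\bar u\nabla u=\nabla\varphi+\overline{(u-c)}\,\nabla u-(u-c)\nabla\bar c .$$
By Hölder's inequality with exponents $2/\mu$, $2$ and $q$, followed by (3.3) and Lemma 3.2,
$$|\mathrm{(II)}-a(\varphi,G)|\lesssim\sum_{k=0}^n2^{-k\mu}e_k\cdot e_k\cdot2^{k\mu}\lesssim\|u\|_{1,2}^2 .$$

The definition of $G$ gives $a(\varphi,G)=\ell_r(\varphi)-(\varphi\,|\,G)$. On $B_r$ the functions $c$ and $\Phi$ are constant, and $c=\ell_r(u)$ there. Hence
$$\operatorname{Re}\ell_r(\varphi)=\tfrac12|\ell_r(u)|^2 .$$
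On $T_k$ we have $|c|\lesssim(1+k)^{1/2}\|u\|_{1,2}$ and $|\Phi|\lesssim(1+k)\|u\|_{1,2}^2$. By (3.3), also $\|u-c\|_{L^2(T_k)}\lesssim2^{-k}e_k$. Summing over $k$ gives $\|\varphi\|_2\lesssim\|u\|_{1,2}^2$. Since $\|G\|_2\lesssim1$, we conclude that
$$\operatorname{Re}\mathrm{(II)}\ge\tfrac12|\ell_r(u)|^2-C\|u\|_{1,2}^2.$$
Adding the estimate for (I) completes the proof. ∎

## 4. From weighted positivity to (G)

In this section $\omega(A)\le\omega\le\pi/4$. We prove Theorem 1.2 and the positive part of Theorem 1.1 (i). Both follow from a local bound for solutions.

**Proposition 4.1.** *Let $y\in\overline\Omega$ and $\rho\in(0,1]$; if $\Omega=\mathbb R^2$, any $\rho>0$ is allowed. Let $u\in V$ and $f\in L^2(\Omega)$ satisfy $a(u,v)=(f\,|\,v)$ for all $v\in V$ that vanish outside $B_{\rho/2}$. Put*
$$M:=\rho^{-1}\|u\|_{L^2(\Omega\cap B_\rho)}+\rho\|f\|_{L^2(\Omega\cap B_\rho)}.$$
*Then*
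$$\cos(2\omega)\int_{\Omega\cap B_{\rho/8}}\log\frac\rho{|x-y|}\,|\nabla u|^2\,dx\lesssim M^2.\tag{4.1}$$
*If $y\in\Omega$ is a Lebesgue point of $u$, then also $|u(y)|\lesssim M$.*

**Proof.** By scaling we may take $\rho=1$. Choose a real $\chi\in C_c^\infty(B_{1/4})$ with $\chi=1$ on $B_{1/8}$, and put $w:=\chi u$. Caccioppoli's inequality gives
$$\|\nabla u\|_{L^2(\Omega\cap B_{1/4})}+\|w\|_{1,2}\lesssim M.$$
By (2.3), $v:=wG$ belongs to $V$. The equation with test function $\chi v$ yields
$$a(w,v)=(f\,|\,\chi v)+\int_\Omega u\,A\nabla\chi\cdot\overline{\nabla v}-\bar v\,A\nabla u\cdot\nabla\chi .$$
By (2.2) and Lemma 3.2, the first term is at most $M\|w\|_4\|G\|_4\lesssim M^2$ in modulus. The integral extends only over $\Omega\cap T_2$. There $G$ is bounded and $\nabla G$ is bounded in $L^q$, so the $H^1$-norm of $v$ on this set is $\lesssim M$. Hence $|a(w,wG)|\lesssim M^2$.

Theorem 3.1 applied to $w$ now gives
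$$|\ell_r(u)|^2+\cos(2\omega)\int_{\Omega\cap B_{1/8}}\vartheta_r|\nabla u|^2\lesssim M^2,$$
uniformly in $r=2^{-n}$. Let $n\to\infty$. ∎

**Proof of Theorem 1.2 and of (G) for $\omega\le\pi/4$.** Let $\rho:=\min(\sqrt t,1)$, or $\rho:=\sqrt t$ if $\Omega=\mathbb R^2$. Apply Proposition 4.1 to $u=e^{-tL}1_Eh$ and $f=Lu$. Since $\rho\le\sqrt t$, Proposition 2.2 gives
$$\|1_Fe^{-tL}1_Eh\|_\infty\lesssim\rho^{-1}e^{-c\operatorname{dist}(E,F)^2/t}\|h\|_2 .$$
By the Dunford–Pettis theorem, $e^{-tL}$ has a measurable kernel $K_t$. Let $E$ and $F$ run through the intersections of $O$ with a grid of squares of side $\sqrt t$, and sum over $E$. With a smaller $c$, we obtain
$$\int_O|K_t(x,z)|^2e^{c|x-z|^2/t}\,dz\lesssim\rho^{-2}\qquad\text{for a.e. }x\in O.$$
The same argument for $L^*$ gives this bound with the variables of $K_t$ exchanged. Since
$$K_{2t}(x,y)=\int_OK_t(x,z)K_t(z,y)\,dz,$$
the Cauchy–Schwarz inequality yields $|K_{2t}(x,y)|\lesssim\rho^{-2}e^{-c|x-y|^2/(4t)}$. This proves both claims. ∎

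## 5. From weighted positivity to (W)

Now let $\Omega=\mathbb R^2$ and $D=O^c$. Fix $x_0\in\partial O$ and use the notation of Section 3 with $y=x_0$. Implicit constants may also depend on the angle.

For a compact subset $K$ of an open set $U$, let $\operatorname{cap}(K;U)$ be the infimum of $\|\nabla\varphi\|_2^2$ over real $\varphi\in C_c^\infty(U)$ with $\varphi\ge1$ on $K$. One may also require that $0\le\varphi\le1$ and $\varphi=1$ near $K$ [7, Rem. A.1]. Put
$$C_k:=\overline{B_{2^{-k}}}\setminus B_{2^{-k-1}},\qquad C_k^*:=B_{2^{-k+1}}\setminus\overline{B_{2^{-k-2}}},\qquad\delta_k:=\operatorname{cap}(D\cap C_k;C_k^*).$$

**Theorem 5.1.** *Let $\omega(A)<\pi/4$. Then $x_0$ is regular for $L$ if and only if*
$$\sum_{k\ge1}k\,\delta_k=\infty.\tag{5.1}$$

Condition (5.1) is a form of Wiener's condition in the plane. It does not involve $A$, and the theorem applies to $A=\mathrm{Id}$. So the positive part of Theorem 1.1 (ii) follows.

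We use two standard facts. Points have capacity zero. A function in $H^1(\mathbb R^2)$ lies in $H^1_0(O)$ if and only if its quasicontinuous representative vanishes quasi-everywhere on $O^c$ [1, Thm. 9.1.3].

**Proof. Sufficiency.** Let $u\in H^1_0(O)$ solve $Lu=0$ near $x_0$, and put $m_k:=(u)_{C_k^*}$. We first observe that
$$\delta_k|m_k|^2\lesssim\|\nabla u\|^2_{L^2(C_k^*)}.\tag{5.2}$$
By density it suffices to check this for $u\in C_c^\infty(O)$ with $m_k\ne0$. Let $\eta\in C_c^\infty(C_k^*)$ equal $1$ on $C_k$, with $|\nabla\eta|\lesssim2^k$. Then $\eta\operatorname{Re}(1-u/m_k)$ is admissible for $\delta_k$, and Poincaré's inequality gives (5.2).

Since $\cos(2\omega(A))>0$, estimate (4.1) implies $\sum_kk\|\nabla u\|^2_{L^2(C_k^*)}<\infty$. Thus (5.1) and (5.2) force $\liminf_k|m_k|=0$. For large $k$ and $R=2^{-k+1}$, Proposition 4.1 and Poincaré's inequality give
$$\|u\|_{L^\infty(B_{R/2})}\lesssim R^{-1}\|u\|_{L^2(B_R)}\lesssim|m_k|+\|\nabla u\|_{L^2(B_R)}.$$
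The right side tends to $0$ along a subsequence, and the left side decreases with $R$. As $u$ is continuous in $O$ near $x_0$, it tends to $0$ at $x_0$.

**Necessity.** Suppose that the series converges. Choose $W_k\in C_c^\infty(C_k^*)$ with values in $[0,1]$, equal to $1$ near $D\cap C_k$, and with $\|\nabla W_k\|_2^2\le\delta_k+2^{-k}$. For $N\ge4$ put
$$W:=\sup_{k\ge N}W_k\in H^1_0(B_{1/4}),\qquad\epsilon^2:=\sum_{k\ge N}k(\delta_k+2^{-k}).$$
Then $\epsilon\to0$ as $N\to\infty$. Since the sets $C_k^*$ have bounded overlap, $\int\vartheta_r|\nabla W|^2\lesssim\epsilon^2$ for all $r$.

Let $O_N:=B_{1/4}\setminus(D\cap\overline{B_{2^{-N}}})$. By the Lax–Milgram lemma there is $U\in W+H^1_0(O_N)$ with $a(U,v)=0$ for all $v\in H^1_0(O_N)$. It satisfies $\|U\|_{1,2}\lesssim\epsilon$. We claim that
$$|\ell_r(U)|\lesssim\epsilon\qquad(r=2^{-n},\ n\ge4).\tag{5.3}$$

Put $I:=\int\vartheta_r|\nabla U|^2<\infty$. By (2.3), $(U-W)G\in H^1_0(O_N)$. Therefore
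$$|a(U,UG)|=|a(U,WG)|\lesssim\int|G|\,|\nabla U|\,|\nabla W|+\int W|\nabla U|\,|\nabla G|.$$
Lemma 3.2 gives $|G|\lesssim\vartheta_r$ on $B_{1/4}$, so the first integral is $\lesssim\epsilon I^{1/2}$.

For the second integral, note that $T_k$ meets $C_j^*$ only if $j\ge k-1$. Sobolev's inequality for $W_j$ gives
$$2^{k\mu}\|W\|_{L^{2/\mu}(T_k)}\lesssim\sum_{j\ge\max(k-1,N)}2^{(k-j)\mu}\|\nabla W_j\|_2 .$$
As a sequence in $k$, the right side has $\ell^2$-norm $\lesssim\epsilon$. Hölder's inequality on each $T_k$ and Lemma 3.2 therefore bound the second integral by $C\epsilon\|\nabla U\|_2\lesssim\epsilon^2$.

Theorem 3.1 now yields $|\ell_r(U)|^2+I\lesssim\epsilon I^{1/2}+\epsilon^2$, which proves (5.3).

Fix $N$ so large that $|\ell_r(U)|\le1/2$ for all these $r$. Take $\chi\in C_c^\infty(B_{2^{-N}})$ with $\chi=1$ near $x_0$. The function
$$u:=\chi(1-U)=\chi(1-W)+\chi(W-U)$$
vanishes quasi-everywhere on $D$, so it belongs to $H^1_0(O)$. It solves $Lu=0$ in $O$ near $x_0$, and $|\ell_r(u)|\ge1/2$ for all small $r=2^{-n}$. Hence $u$ does not tend to $0$ at $x_0$. ∎

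## 6. Counterexamples in dimension $d=2$

The next result completes the proof of Theorem 1.1.

**Theorem 6.1.** *Let $\omega\in[\pi/4,\pi/2)$. There are a bounded domain $O\subseteq\mathbb R^2$ with $0\in\partial O$ and a measurable function $\sigma$ with values in $\{e^{-i\omega},e^{i\omega}\}$ such that the Dirichlet realization of $L=-\operatorname{div}(\sigma\nabla\cdot)$ has the following properties.*

*(i) Condition (5.1) holds at $0$, but $0$ is not regular for $L$.*

*(ii) If $\omega>\pi/4$, then for every $t>0$ there is $h\in C_c^\infty(O)$ such that $e^{-tL}h$ is unbounded.*

We add the holes one at a time. Write $\alpha:=e^{-i\omega}$, $\beta:=e^{i\omega}$ and $\mathbb D:=B(0,1)$. Call $(O_0,\sigma_0)$ a **configuration** if $O_0\subseteq\mathbb D$ is open and contains $0$, and $\sigma_0\colon\mathbb D\to\{\alpha,\beta\}$ is measurable and equals $\alpha$ near $0$.

Let $R_0\colon L^2(\mathbb D)\to H^1_0(O_0)$ be the solution operator of $-\operatorname{div}(\sigma_0\nabla u)=f$. By interior $H^2$-regularity, $R_0$ maps boundedly into $W^{1,4}\subseteq C^{1/2}$ on a disc around $0$. In particular,
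$$\psi_0(f):=(R_0f)(0)$$
is a bounded functional on $L^2(\mathbb D)$.

Given $s\in(0,1]$ and a large integer $k$, put
$$y:=(3\cdot2^{-k-2},0),\qquad S:=\log\frac1{|y|},\qquad I:=B\big(y,\tfrac12|y|\big),\qquad K:=\overline{B\big(y,\tfrac12|y|e^{-S/s}\big)}.\tag{6.1}$$
We obtain a new configuration by removing $K$ from $O_0$ and changing the coefficient to $\beta$ on $I$. Denote its coefficient, solution operator and functional by $\sigma'$, $R'$ and $\psi'$.

**Lemma 6.2.** *As $k\to\infty$,*
$$\|R'-R_0\|_{L^2\to H^1}\to0,\qquad\big\|\psi'-(1+se^{2i\omega})^{-1}\psi_0\big\|_{(L^2)^*}\to0 .$$

**Proof.** Constants may depend on $O_0,\sigma_0,s,\omega$, but not on $k$ or $f$. Let $\|f\|_2\le1$, $u_0:=R_0f$ and $c:=u_0(0)$. Fix $r_0$ such that $\overline{B(0,2r_0)}\subseteq O_0$ and $\sigma_0=\alpha$ on this disc.

**The corrector.** For large $k$, the coefficient $\sigma'$ is a function of $|x-y|$ on $B(y,r_0)$. Let $\rho$ be the radius of $K$, and define
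$$w(x):=J\int_{\max(|x-y|,\rho)}^{r_0}\frac{d\tau}{\tau\,\sigma'(\tau)}\quad\text{on }B(y,r_0),\qquad w:=0\ \text{ elsewhere}.$$
We choose $J$ such that $w=1$ on $K$, that is,
$$J^{-1}=\frac1\alpha\log\frac{2r_0}{|y|}+\frac S{s\beta}=S\Big(\frac1\alpha+\frac1{s\beta}\Big)+O(1).$$
The bracket has positive real part. Hence $|J|\lesssim S^{-1}$ and $\|\nabla w\|_2^2\lesssim S^{-1}$. Moreover,
$$1-w(0)=1-\frac J\alpha\log\frac{r_0}{|y|}\longrightarrow\frac1{1+s\beta/\alpha}=\frac1{1+se^{2i\omega}}.\tag{6.2}$$

On $B(y,r_0)\setminus K$ we have $\sigma'\nabla w=-J(x-y)/|x-y|^2$. Thus, for $v\in H^1_0(O_0\setminus K)$, the integral $\int\sigma'\nabla w\cdot\overline{\nabla v}$ equals $-2\pi J$ times the mean of $\bar v$ over $\partial B(y,r_0)$. This gives
$$\Big|\int\sigma'\nabla w\cdot\overline{\nabla v}\Big|\lesssim S^{-1}\|\nabla v\|_2.\tag{6.3}$$

**The approximate solution.** Choose $\zeta\in C_c^\infty(B(y,\frac34|y|))$ with $\zeta=1$ on $I$ and $|\nabla\zeta|\lesssim|y|^{-1}$. Then
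$$\tilde u:=u_0-\zeta(u_0-c)-cw$$
equals $c(1-w)$ on $I$, so it belongs to $H^1_0(O_0\setminus K)$. The regularity of $u_0$ near $0$ gives
$$\|\nabla u_0\|_{L^2(I)}+\|\nabla(\zeta(u_0-c))\|_2\lesssim|y|^{1/2}.$$
Together with (6.3), this shows that
$$\Big|\int\sigma'\nabla\tilde u\cdot\overline{\nabla v}-(f\,|\,v)\Big|\lesssim S^{-1}\|\nabla v\|_2\qquad(v\in H^1_0(O_0\setminus K)).$$
By ellipticity, $z:=R'f-\tilde u$ satisfies $\|\nabla z\|_2\lesssim S^{-1}$. Hence $\|R'f-u_0\|_{1,2}\lesssim S^{-1/2}$, which is the first claim.

**The value at the origin.** On $B(0,|y|/4)$ we have $\zeta=0$, the function $w$ is harmonic, and both $R'f$ and $u_0$ solve $-\alpha\Delta u=f$. So $z$ is harmonic there. The mean value property and the logarithmic bound for averages from the proof of Lemma 3.2 give
$$|z(0)|=|(z)_{B(0,|y|/4)}|\lesssim S^{1/2}\|z\|_{1,2}\lesssim S^{-1/2}.$$
Since $\psi'(f)=c(1-w(0))+z(0)$, the second claim follows from (6.2). ∎

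**Proof of Theorem 6.1.** Put $s_j:=-\cos(2\omega)$ if $\omega>\pi/4$, and $s_j:=1/j$ if $\omega=\pi/4$. In both cases $\sum_js_j=\infty$. Define
$$P_0:=1,\qquad P_j:=\prod_{l=1}^j(1+s_le^{2i\omega})^{-1}.$$
If $\omega>\pi/4$, then $|P_j|=(\sin2\omega)^{-j}\to\infty$. If $\omega=\pi/4$, then $|P_j|^{-2}=\prod_{l\le j}(1+l^{-2})$ is bounded. In both cases $\inf_j|P_j|>0$.

**The construction.** Start with $O_0=\mathbb D$, $\sigma_0=\alpha$ and $r_0=1$. Clearly $\psi_0\ne0$.

At step $j\ge1$, apply Lemma 6.2 with $s=s_j$. Choose $k_j>k_{j-1}$ so large that the closed disc $\overline{I_j}$ is disjoint from the earlier ones, and such that the new configuration $(O_j,\sigma_j)$ satisfies
$$\|R_j-R_{j-1}\|\le2^{-j}r_{j-1},\qquad\|P_j^{-1}\psi_j-P_{j-1}^{-1}\psi_{j-1}\|\le2^{-j-1}\|\psi_0\|.$$
Then use the Hölder bound for $R_jf$ near $0$ to choose $r_j\le r_{j-1}/2$ with
$$|(R_jf)_{B(0,r_j)}-\psi_j(f)|\le2^{-j}\|f\|_2\qquad(f\in L^2(\mathbb D)).$$

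The operators $R_j$ converge in norm to some $R$. The functionals $P_j^{-1}\psi_j$ converge in norm to some $\psi$ with $\|\psi-\psi_0\|\le\frac12\|\psi_0\|$, so $\psi\ne0$. By Cauchy–Schwarz,
$$|(Rf-R_jf)_{B(0,r_j)}|\le r_j^{-1}\|R-R_j\|\,\|f\|_2\le2^{-j}\|f\|_2.$$
It follows that
$$P_j^{-1}(Rf)_{B(0,r_j)}\longrightarrow\psi(f)\qquad(f\in L^2(\mathbb D)).\tag{6.4}$$

Let $O:=\mathbb D\setminus(\{0\}\cup\bigcup_jK_j)$, which is a domain. Let $\sigma:=\beta$ on $\bigcup_jI_j$ and $\sigma:=\alpha$ elsewhere.

The function $Rf$ belongs to every $H^1_0(O_j)$. So it vanishes quasi-everywhere on $O^c$ and lies in $H^1_0(O)$. On the support of a given test function in $C_c^\infty(O)$ we have $\sigma_j=\sigma$ for large $j$. Passing to the limit in the equations gives $Rf=L^{-1}(f|_O)$. By (6.4), $\psi(f)$ depends only on $f|_O$. Thus $\psi$ is a nonzero bounded functional on $L^2(O)$.

**Proof of (i).** Choose $f\in C_c^\infty(O)$ with $\psi(f)\ne0$. Then $u=Rf$ solves $Lu=0$ near $0$. By (6.4), it does not tend to $0$ at the origin.

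On the other hand, for large $j$ the data (6.1) of step $j$ satisfy $K_j\subseteq C_{k_j}$, $C_{k_j}^*\subseteq B(y_j,4|y_j|)$ and $\log8\le S_j\le k_j$. The capacity of two concentric discs therefore gives
$$\delta_{k_j}\ge\frac{2\pi}{\log8+S_j/s_j}\ge\frac{\pi s_j}{k_j}.$$
Since $\sum_js_j=\infty$, condition (5.1) holds.

**Proof of (ii).** The operator $L^*$ is invertible, and $e^{-tL^*}$ is injective because the semigroup is analytic. Hence the bounded operator $Le^{-tL}$ has dense range. It follows that $\psi(Le^{-tL}h)\ne0$ for some $h\in C_c^\infty(O)$. As $e^{-tL}h=R(Le^{-tL}h)$ and $|P_j|\to\infty$, relation (6.4) shows that $e^{-tL}h$ is unbounded. ∎

## 7. Counterexamples in dimension $d\ge3$

We prove Theorem 1.3. As in [15, 21], we prescribe a singular homogeneous solution and look for coefficients that are homogeneous of degree zero. The sharp exponents come from letting the coefficients act along logarithmic spirals.

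Put $\nu:=d-2$. For $\gamma\in(0,\nu/2)$ let
$$u(x):=|x|^{-\gamma-1}(x_1+ix_2).$$
Then $u\in H^1_{\mathrm{loc}}(\mathbb R^d)$, and $u\notin L^q_{\mathrm{loc}}(\mathbb R^d)$ for $q\ge d/\gamma$. The first step is to transfer this singularity to the semigroup.

**Lemma 7.1.** *Let $A$ be elliptic, homogeneous of degree zero and smooth outside $0$. Suppose that $\operatorname{div}(A\nabla u)=0$ in $\mathbb R^d\setminus\{0\}$. Then $u$ is a weak solution in $\mathbb R^d$, and $e^{-tL}$ is not $L^q$-bounded for any $t>0$ and any finite $q>d/\gamma$.*

**Proof.** The first claim holds because a point has capacity zero.

Suppose that $e^{-tL}$ is $L^q$-bounded for one $t$. By dilation invariance it is then $L^q$-bounded uniformly in $t>0$. By Sobolev's inequality, $e^{-L}$ also maps $L^2$ into $L^{2^*}$, where $2^*=2d/(d-2)<q$. Interpolation shows that $e^{-L}$ maps $L^{q_j}$ into $L^{q_{j+1}}$, where $q_0=2$ and
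$$\frac1{q_{j+1}}-\frac1q=\frac{1/2^*-1/q}{1/2-1/q}\Big(\frac1{q_j}-\frac1q\Big).$$
In particular, $q_j\to q$.

Take $\chi\in C_c^\infty(\mathbb R^d)$ with $\chi=1$ near $0$. Then $v:=\chi u$ belongs to the domain of $L$, and $Lv\in C_c^\infty(\mathbb R^d)$. Therefore
$$v=e^{-jL}v+\int_0^je^{-tL}Lv\,dt\in L^{q_j}\qquad(j\in\mathbb N).$$
This is false once $q_j\ge d/\gamma$. ∎

**Proof of Theorem 1.3.** For $\tau,\tau'\in\mathbb C$, define a vector field and a bounded matrix function by
$$X_\tau(x):=x+\tau(-x_2,x_1,0,\dots,0),\qquad M_{\tau',\tau}(x)\xi:=|x|^{-2}(X_\tau\cdot\xi)\,X_{\tau'}.$$
We have $X_\tau\cdot\nabla u=(i\tau-\gamma)u$ and $\operatorname{div}(|x|^{-2}X_{\tau'})=\nu|x|^{-2}$. Hence, outside $0$,
$$\operatorname{div}(M_{\tau',\tau}\nabla u)=(i\tau-\gamma)(\nu-\gamma+i\tau')\frac u{|x|^2},\qquad\Delta u=-b\,\frac u{|x|^2},\tag{7.1}$$
where $b:=\gamma(\nu-\gamma)+d-1>0$.

**Proof of (i).** Let $\omega:=\arccos(1-2/p)$. For $\theta\in(0,\omega)$ put
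$$\gamma:=\tfrac\nu2(1-\cos\theta),\qquad\tau:=\tfrac\nu2\sin\theta .$$
As $\theta\to\omega$ we have $\gamma\to\nu/p>d/q$. So we can fix $\theta$ with $q>d/\gamma$. With these values,
$$(\pm i\tau-\gamma)(\nu-\gamma\pm i\tau)=\tfrac{\nu^2}4(e^{\pm2i\theta}-1),$$
and
$$\sum_\pm e^{\mp i\omega}\,\tfrac{\nu^2}4(e^{\pm2i\theta}-1)=\nu^2\sin\theta\,\sin(\omega-\theta)=:m>0 .$$
By (7.1), $u$ solves $\operatorname{div}(A\nabla u)=0$ outside $0$ for the complex symmetric matrix
$$A:=\mathrm{Id}+\frac bm\big(e^{-i\omega}M_{\tau,\tau}+e^{i\omega}M_{-\tau,-\tau}\big).$$

Put $Q_\pm:=\frac bm|x|^{-2}|X_{\pm\tau}\cdot\xi|^2$. Since $\tau$ is real,
$$A\xi\cdot\bar\xi=|\xi|^2+e^{-i\omega}Q_++e^{i\omega}Q_-,\qquad|A\xi\cdot\xi|\le|\xi|^2+Q_++Q_- .$$
Thus $A$ is elliptic with $\omega(A)\le\omega$. As $\cos\omega=1-2/p$, we also have
$$\operatorname{Re}(A\xi\cdot\bar\xi)-(1-2/p)\,|A\xi\cdot\xi|\ge\tfrac2p|\xi|^2 .$$
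So $A$ is $p$-elliptic, and Lemma 7.1 applies.

**Proof of (ii).** Choose $\gamma\in(d/q,\nu/2)$ and $\tau:=-i\nu/2$. The matrix $M_{\bar\tau,\tau}$ is Hermitian and nonnegative, because
$$M_{\bar\tau,\tau}\xi\cdot\bar\xi=|x|^{-2}|X_\tau\cdot\xi|^2.$$
The corresponding factor in (7.1) equals $(\nu/2-\gamma)^2$. Hence Lemma 7.1 applies to
$$A:=\mathrm{Id}+b\,(\nu/2-\gamma)^{-2}M_{\bar\tau,\tau}.\qquad∎$$

## References

[1] D. R. Adams, L. I. Hedberg, *Function Spaces and Potential Theory*, Springer, 1996.

[2] W. Arendt, A. F. M. ter Elst, Gaussian estimates for second order elliptic operators with boundary conditions, *J. Operator Theory* 38 (1997).

[3] P. Auscher, Regularity theorems and heat kernel for elliptic operators, *J. London Math. Soc.* 54 (1996).

[4] P. Auscher, S. Bortz, M. Egert, O. Saari, Nonlocal self-improving properties: a functional analytic approach, *Tunis. J. Math.* 1 (2019).

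[5] P. Auscher, T. Coulhon, P. Tchamitchian, Absence de principe du maximum pour certaines équations paraboliques complexes, *Colloq. Math.* 71 (1996).

[6] P. Auscher, A. McIntosh, P. Tchamitchian, Heat kernels of second order complex elliptic operators and applications, *J. Funct. Anal.* 152 (1998).

[7] T. Böhnlein, S. Ciani, M. Egert, Gaussian estimates vs. elliptic regularity on open sets, arXiv:2307.03648.

[8] A. Carbonaro, O. Dragičević, Convexity of power functions and bilinear embedding for divergence-form operators with complex coefficients, *J. Eur. Math. Soc.* 22 (2020).

[9] A. Cialdea, V. Maz'ya, Criterion for the $L^p$-dissipativity of second order differential operators with complex coefficients, *J. Math. Pures Appl.* 84 (2005).

[10] D. Cioranescu, F. Murat, A strange term coming from nowhere, in: *Topics in the Mathematical Modelling of Composite Materials*, Birkhäuser, 1997.

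[11] E. B. Davies, Limits on $L^p$ regularity of self-adjoint elliptic operators, *J. Differential Equations* 135 (1997).

[12] M. Dindoš, J. Pipher, Regularity theory for solutions to second order elliptic operators with complex coefficients and the $L^p$ Dirichlet problem, *Adv. Math.* 341 (2019).

[13] M. Egert, On $p$-elliptic divergence form operators and holomorphic semigroups, *J. Evol. Equ.* 20 (2020).

[14] A. F. M. ter Elst, R. Haller-Dintelmann, J. Rehberg, P. Tolksdorf, On the $L^p$-theory for second-order elliptic operators in divergence form with complex coefficients, *J. Evol. Equ.* 21 (2021).

[15] J. Frehse, An irregular complex valued solution to a scalar uniformly elliptic equation, *Calc. Var. Partial Differential Equations* 33 (2008).

[16] S. Hofmann, S. Mayboroda, A. McIntosh, Second order elliptic operators with complex bounded measurable coefficients in $L^p$, Sobolev and Hardy spaces, *Ann. Sci. Éc. Norm. Supér.* 44 (2011).

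[17] P. W. Jones, Quasiconformal mappings and extendability of functions in Sobolev spaces, *Acta Math.* 147 (1981).

[18] H. Li, Counterexamples for polyharmonic Dirichlet problems and $m$-harmonic capacity, arXiv:2611.39554.

[19] W. Littman, G. Stampacchia, H. F. Weinberger, Regular points for elliptic equations with discontinuous coefficients, *Ann. Scuola Norm. Sup. Pisa* 17 (1963).

[20] V. Maz'ya, The Wiener test for higher order elliptic equations, *Duke Math. J.* 115 (2002); see also arXiv:math/0304395.

[21] V. G. Maz'ya, S. A. Nazarov, B. A. Plamenevskiĭ, Absence of a De Giorgi-type theorem for strongly elliptic equations with complex coefficients, *Zap. Nauchn. Sem. LOMI* 115 (1982).

[22] E. M. Ouhabaz, Gaussian upper bounds for heat kernels of second-order elliptic operators with complex coefficients on arbitrary domains, *J. Operator Theory* 51 (2004).
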